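# Heterogeneity and Feedback in Short Panels: Nonparametric Identification and Its Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study panel data models in which the outcome distribution has no parametric form and covariates may respond arbitrarily to all past outcomes and to an unobserved type. We show that three periods identify the outcome distribution, the type distribution and the feedback process under two conditions. Enough transformations of the outcome must have a mean that depends on the type but not on the covariate, and the past must be a relevant instrument. For a class of transformation, count and duration models with compactly supported types, the second condition can be dropped: identification holds for every feedback process with strict overlap. When covariates take $m$ values and outcomes take $n$ values, we show that a long enough panel generically identifies $R$ types if and only if $R\le n+\lfloor (n-2)/(m-1)\rfloor$. This bound does not grow with the length of the panel, and equals two for binary outcomes.

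## 1 Introduction

Covariates in economic panels are often chosen in response to earlier outcomes. Firms adjust inputs after a productivity shock, and workers enter training after a dip in earnings. These choices also depend on permanent traits that the researcher does not see. In linear models, the combination of such feedback with unobserved heterogeneity has long been understood (Arellano and Bond, 1991). Nonlinear models have proved much harder. Arellano and Honoré (2001, p. 3265) named the exclusion of feedback as the main limitation of that literature, and Bonhomme, Dano and Graham (2025) report that this remains largely true.

In this paper, we ask whether a short panel can identify a nonlinear model when the outcome distribution is nonparametric and the feedback is unrestricted. To our knowledge, this question was open. We consider the model

$$Y_t\mid (X^t,Y^{t-1},A)\sim K(\cdot\mid X_t,A),\qquad X_t\mid (X^{t-1},Y^{t-1},A)\sim g_t(\cdot\mid X^{t-1},Y^{t-1},A), \tag{1}$$

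where $A$ is an unobserved type with distribution $\pi$, and $\pi$, $K$ and the $g_t$ are all unknown.

Our starting point is an idea that Bunting, Diegert and Maurel (2024) use to identify learning models. However choices are made, none has yet responded to the newest outcome. Given the history, that outcome is therefore an undistorted mixture over the agent's private type. Inverting the mixture gives the joint distribution of history and type, after which selection can be removed by reweighting. Their inversion relies on normality, through Bruni and Koch (1985). We show that the inversion can itself be learned from the data, as the solution of a linear conditional moment equation. We call its solutions *bridges*.

We obtain three results. First, three periods identify all of model (1) if bridges are plentiful and the past is a relevant instrument (Theorem 1). The type may be continuous and multivariate, and time effects are allowed. Two periods do not suffice.

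Second, for a class of outcome distributions with compactly supported types, identification holds for every feedback process with strict overlap, without any completeness or rank condition on the feedback (Theorem 2). The class includes the multi-spell mixed proportional hazards model with nonparametric, covariate-specific baseline hazards.

Third, we determine exactly how many types are generically identified when covariates and outcomes are finitely supported (Theorem 3). Up to a threshold, a panel of explicit length identifies the type and outcome distributions. Above it, every small perturbation of these distributions fits the data, however long the panel.

#### Related literatures

The closest work is by Bonhomme, Dano and Graham (2023, 2025), who also leave feedback unrestricted; Bonhomme (2025) surveys the area. Their 2025 paper characterizes the valid moment conditions for a given parametric family of outcome distributions, and proves point identification in a Weibull duration model with lagged duration dependence. Our bridge property is their feedback-robustness condition, and our moment equation extends the quasi-differencing of Chamberlain (2022) and Wooldridge (1997). What is new is that the bridges, and then the whole latent structure, are recovered without knowing the family. Their 2023 paper proves non-identification for a binary outcome and a binary covariate. The negative half of Theorem 3 extends their backward induction, and the positive half shows that the resulting threshold is sharp. Botosaru, Loh and Muris (2026) and Chesher, Rosen and Zhang (2026) characterize identified sets under feedback.

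Existing nonparametric point identification results restrict the feedback or use long panels. Robins (1986) takes feedback to be the same for all types. Kasahara and Shimotsu (2009), Hu and Shum (2012) and Higgins and Jochmans (2023) take it to be Markov. These results are not nested with ours, since they do not need bridges. Proxy methods (Miao, Geng and Tchetgen Tchetgen, 2018; Deaner, 2018), from which we borrow the term "bridge", need a proxy that does not affect treatment. In (1), every past outcome may do so. Zhang (2026) allows selection on types and lagged outcomes, but uses a long pretreatment history.

Finally, we use several classical tools. Recovering a mixture from three repeated measurements goes back to the selection-free literature (see Bonhomme, Jochmans and Robin, 2016). Lemma 2 uses the fact, due to von Neumann, that multiplicative isometries are changes of variable. Our tail argument is in the tradition of Teicher (1963) and Jochmans, Henry and Salanié (2017). The last step of Theorem 3(i) is a version of Prony's method.

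#### Organization of the paper

Section 2 presents the model and defines bridges. Section 3 states the results, and Section 4 concludes. Proofs are in the appendix.

*Notation*: we write $Z_t=(X_t,Y_t)$, $Z^t=(Z_1,\dots,Z_t)$ and $H_t=(Z^{t-1},X_t)$. All spaces are standard Borel, all functions are measurable, and equalities between random variables hold almost surely. A tilde marks the objects of an alternative model.

## 2 Set-up

The distribution of $Z^T$ is observed. Covariates, outcomes and types take values in $\mathcal X$, $\mathcal Y$ and $\mathcal A$.

**Assumption N1.** *For each $t$, the distribution of $Y_t$ given $(H_t,A)$ is $K(\cdot\mid X_t,A)$.*

This is sequential exogeneity given the type. Time effects are accommodated by making the date a component of $X_t$. The kernels $g_1,\dots,g_T$ in (1) are arbitrary, so they may reflect learning, private information or biased beliefs.

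A *model* is a collection $M=(\pi,K,g_1,\dots,g_T)$. Two models are *observationally equivalent* if they imply the same distribution of $Z^T$. We call $\tilde M$ a *relabeling* of $M$ if there is a map $\psi$, one-to-one on a set of $\pi$-probability one, such that $(Z^T,\psi(A))$ under $M$ has the distribution of $(Z^T,\tilde A)$ under $\tilde M$. Since types have no natural units, this is the most one can hope to identify.

**Bridges.** For bounded $b:\mathcal X\times\mathcal Y\to\mathbb R$, write $Kb(x,a)=\int b(x,y)K(dy\mid x,a)$. We call $b$ a *bridge*, with *image* $c$, if $Kb(x,a)=c(a)$ for all $x$ and $a$. A bridge is thus a noisy measurement of the type whose mean cannot be moved by the choice of $x$.

**Assumption N2.** *The images of bridges are dense in $L^2(\pi)$.*

Assumption N2 concerns only $K$ and $\pi$, and the researcher need not know the bridges. In the following examples, density follows from uniqueness of Fourier or Laplace transforms.

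1. *Transformation models.* Let $Y=\tau_x(A+\epsilon_x)$, where $A\in\mathbb R^p$, $\tau_x$ is one-to-one, and $\epsilon_x$ is independent of $A$ with characteristic function $\varphi_x$. Suppose $\inf_x|\varphi_x(s)|>0$ for each $s$. The real and imaginary parts of $e^{is^\intercal\tau_x^{-1}(y)}/\varphi_x(s)$ are bridges, with images $\cos(s^\intercal a)$ and $\sin(s^\intercal a)$. If $A$ is bounded, values of $s$ near zero suffice.
2. *Counts.* Let $Y$ be Poisson with mean $\lambda(x)A$, where $\inf\lambda>0$. For $0<s\le\inf\lambda$, the function $(1-s/\lambda(x))^y$ is a bridge with image $e^{-sa}$.
3. *Durations.* Let $\Pr(Y>y\mid x,a)=e^{-\Lambda_x(y)/a}$, where $\Lambda_x$ increases continuously and strictly from $0$ to $\infty$. Then $1\{\Lambda_x(y)>s\}$ is a bridge with image $e^{-s/a}$.

Assumption N2 also holds whenever $\mathcal X$ and $\mathcal A$ are finite and the distributions $K(\cdot\mid x,a)$, $a\in\mathcal A$, are linearly independent for each $x$. In that case every function is an image.

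## 3 Identification

Subsection 3.1 explains the strategy. Subsection 3.2 treats general types, Subsection 3.3 removes the relevance condition, and Subsection 3.4 treats finitely supported models.

### 3.1 Inversion strategy

Bridges can be multiplied across periods, whatever the feedback.

**Lemma 1.** *Let Assumption N1 hold, and let $b_0,\dots,b_l$ be bridges with images $c_0,\dots,c_l$. For $t+l\le T$ and bounded $w$,*

$$E\Big[w(H_t)\prod_{s=0}^l b_s(Z_{t+s})\Big]=E\Big[w(H_t)\prod_{s=0}^l c_s(A)\Big]. \tag{2}$$

The left-hand side involves only observables. Known bridges would therefore reveal the joint distribution of history and type. To find them, note that by (2) every bridge solves

$$E[\,b(Z_3)-b(Z_2)\mid H_2\,]=0. \tag{3}$$

The converse holds when the past is informative enough. With a binary covariate and $X_2=0$, the left-hand side of (3) equals

$$E\big[\,1\{X_3=1\}\,\{Kb(1,A)-Kb(0,A)\}\mid H_2\,\big].$$

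If $Z_1$ shifts the type distribution of switchers sufficiently, this vanishes only when $Kb(1,\cdot)=Kb(0,\cdot)$. Equation (3) never conditions on $X_3$, so it is unaffected by selection on $Y_2$.

### 3.2 General types

In this subsection and the next, $T=3$ unless stated otherwise. We call $M$ *identified* if every observationally equivalent model satisfying Assumptions N1 and N2 is a relabeling of $M$. The feedback of the competing model is not restricted in any way.

**Assumption N3.** *(A) If $u$ is bounded and $E[u(X_3,A)-u(X_2,A)\mid H_2]=0$, then $u(X_3,A)=u(X_2,A)=c(A)$ for some function $c$. (B) The product of the marginal distributions of $X_2$ and $A$ is absolutely continuous with respect to their joint distribution.*

Part (A) is the nonparametric counterpart of the Arellano–Bond requirement that lags predict the change in the covariate. Part (B) is a rectangular support condition.

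**Theorem 1.** *Under Assumptions N1–N3, $M$ is identified.*

The proof has three steps. Equation (3) first shows that the bridges of a competing model also work in the true model. Products of two bridges then give an isometry between the two $L^2$ spaces of types. Finally, using a third bridge as an instrument shows that this isometry preserves products, so that it comes from a change of variable.

**Remark 1 (Relevance).** Assumption N3 holds if the distribution of $(X_2,X_3,A)$ is equivalent to the product of its marginals and the usual bounded completeness condition holds: $E[v(X_2,X_3,A)\mid H_2]=0$ implies $v=0$. For example, let $X_t=(t,D_t)$ and $Y_t=\mu_t+\beta_tD_t+\lambda_tA+\epsilon_t$, with $\lambda_t\ne0$ and $(A,D^3,Y^3)$ jointly normal and nondegenerate. It then suffices that the regression of $(D_3,A)$ on $(D_1,Y_1,D_2)$ has a nonsingular block of coefficients on $(D_1,Y_1)$.

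**Remark 2 (Counterfactuals).** Let $g_t^\circ(\cdot\mid Z^{t-1})$ be a policy that is absolutely continuous with respect to $g_t(\cdot\mid Z^{t-1},A)$. Reweighting the distribution of $(Z^3,A)$ by $\prod_t dg_t^\circ/dg_t$ gives the distribution of $Z^3$ under that policy. The result is invariant to relabeling, and is therefore identified.

**Remark 3 (Two periods).** Three periods are needed even without feedback (cf. Hall and Zhou, 2003). Let $X_t$ be independent noise, and let two equally likely types have Poisson distributions $K_1$ and $K_2$ with means $1$ and $2$. The distributions $(3K_2-K_1)/2$ and $(3K_1+K_2)/4$, with weights $1/5$ and $4/5$, imply the same distribution of $(Y_1,Y_2)$. The first is nonnegative because $K_1\le eK_2$.

### 3.3 Identification for every feedback process

Assumption N3 involves the unknown feedback. We now replace it by overlap and two conditions on the outcome distribution.

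**Assumption F1.** *There are a probability measure $\nu$ on $\mathcal X$ and $\eta\in(0,1)$ such that every $g_t(\cdot\mid z^{t-1},a)$ has a $\nu$-density with values in $[\eta,1/\eta]$.*

**Assumption F2.** *$A$ is real-valued with compact support $S$. For each bounded $b$ and each $a_0\in S$, we have $Kb(x,a)=\sum_{i\ge0}\beta_i(x)(a-a_0)^i$ for all $a\in S$ in a neighborhood of $a_0$. The neighborhood does not depend on $x$, and $\sup_x|\beta_i(x)|\le C^{i+1}$ for some $C$.*

**Assumption F3.** *There are sets $B_\ell\subset\mathcal X\times\mathcal Y$ such that $q_\ell(a)=\int K1_{B_\ell}(x,a)\,\nu(dx)$ is positive on $S$ and, for each $\delta>0$, $q_\ell(a)/q_\ell(a')\to0$ as $\ell\to\infty$, uniformly over $a,a'\in S$ with $a'-a\ge\delta$.*

With finite $\mathcal X$, Assumption F1 says only that choice probabilities are bounded away from zero. It excludes a logit rule with an unbounded index, for which one must use Theorem 1. Assumption F2 is analyticity in the type, and is automatic with finitely many types. Assumption F3 says that extreme outcomes point to high types.

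**Theorem 2.** *Under Assumptions N1, N2 and F1–F3, $M$ is identified.*

The proof is a maximum principle. Suppose a solution of (3) is not a bridge. Consider the highest types for which $Kb$ depends on $x$, and give them a value of $X_2$ that nearly maximizes $Kb$. By overlap, $Kb$ must then fall on average in period 3. Extreme values of $Y_1$ isolate these types, which contradicts (3).

**Corollary 1.** *Let Assumptions N1 and F1 hold, and let $A$ be real-valued with compact support. Then $M$ is identified in each of the following cases.*

*(a) Example 1 with $\epsilon_x=\sigma(x)\zeta+\xi_x$, where $\zeta$ is standard normal, $\sigma$ is bounded away from $0$ and $\infty$, and the $\xi_x$ are independent of $\zeta$, uniformly bounded and otherwise arbitrary.*

*(b) Example 2 with $\lambda$ bounded and $S\subset(0,\infty)$.*

*(c) Example 3 with $S\subset(0,\infty)$.*

*(d) $\mathcal X$ and $\mathcal A$ are finite and, for each $x$, the $K(\cdot\mid x,a)$ are distinct nondegenerate normal distributions.*

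The next result shows that Assumptions N3 and F3 cannot simply be dropped, even in long panels.

**Proposition 1.** *For every $T$, there are two observationally equivalent models with binary covariate, outcome and type that satisfy Assumptions N1, N2, F1 and F2. In one, the covariate has no effect for any type. In the other, its average effect is nonzero.*

### 3.4 Finitely supported models

Let $|\mathcal X|=m\ge2$, $|\mathcal Y|=n\ge2$ and $\mathcal A=\{1,\dots,R\}$ with $R\ge2$. We now impose only Assumption N1, on both the true and the competing model. The parameter $\theta=(\pi,K,g_1,\dots,g_T)$ ranges over a closed product of simplices $\Theta$, and "almost every" refers to Lebesgue measure. Define

$$R^*=\Big\lfloor\frac{mn-2}{m-1}\Big\rfloor=n+\Big\lfloor\frac{n-2}{m-1}\Big\rfloor .$$

For $R\le R^*$, let $d=\min\{R,\ mn-(m-1)R\}\ge2$, and let $j$ be the smallest integer with $\binom{d-1+j}{j}\ge R$. Then $1\le j\le R-1$, and $j=1$ when $R\le n$.

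**Theorem 3.** *(i) Suppose $R\le R^*$ and $T\ge j+2$. For almost every $\theta$, every observationally equivalent $\tilde\theta\in\Theta$ has the same $(\pi,K,g_1,\dots,g_{T-j+1})$, up to a permutation of the types.*

*(ii) Suppose $R>R^*$, and let $T$ be arbitrary. For almost every $\theta$, every $(\tilde\pi,\tilde K)$ close enough to $(\pi,K)$ is part of an observationally equivalent $\tilde\theta\in\Theta$.*

The threshold comes from counting bridges. A bridge has $mn$ coordinates and satisfies $(m-1)R$ linear equations, and the constants always qualify. Up to $R^*$ there are nonconstant bridges, whose products over time separate the types. Beyond $R^*$ there are generically none, and the feedback can absorb any small change in $(\pi,K)$.

**Remark 4 (Size of the bound).** With a binary covariate, $R^*=2n-2$. With a binary outcome, $R^*=2$ for every $m$. By contrast, $2R-1$ binary outcomes identify $R$ types when there is no covariate (Teicher, 1963). In case (ii), no function of $(\pi,K)$ is identified unless it is locally constant, which rules out average treatment effects. In case (i), $R+1$ periods always suffice, and three suffice if $R\le n$. We do not claim that $j+2$ is the smallest possible length.

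## 4 Conclusion

Unrestricted feedback is compatible with nonparametric identification in a short panel. The required inversion of the newest outcome can be learned from a linear moment equation, after which three periods recover the outcome distribution, the heterogeneity and the feedback. In finitely supported models, the existence of a nonconstant bridge is generically both necessary and sufficient for identification in a long enough panel.

Some cases remain outside our results. With a continuum of types, Assumption N2 is a real restriction. It excludes, for instance, a scalar outcome with an unrestricted random intercept and slope, the setting of Chamberlain's (2022) negative result. Theorem 3 assumes no time effects. We also leave estimation for future work.

## A Proofs for the identification section

### A.1 Proof of Lemma 1

Condition on $(H_{t+l},A)$. All factors but the last are then fixed, and by Assumption N1 the last has mean $Kb_l(X_{t+l},A)=c_l(A)$. Repeat with $(H_{t+l-1},A)$, and so on. The argument uses only that $Kb_s(X_{t+s},A)=c_s(A)$ almost surely. ∎

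We will often use the following consequence. Under Assumptions N1 and N2, for $u\in L^2(\pi)$,

$$E[u(A)\mid Z_1]=0\ \Longrightarrow\ u=0. \tag{4}$$

Indeed, $E[u(A)c(A)]=E[u(A)b(Z_1)]=0$ for every bridge $b$ with image $c$.

### A.2 Proof of Theorem 1

The following lemma is used for both Theorems 1 and 2.

**Lemma 2.** *Let $M$ and $\tilde M$ be observationally equivalent and satisfy Assumptions N1 and N2. Suppose that, under $M$, each bounded solution $b$ of (3) satisfies*

$$Kb(X_2,A)=Kb(X_3,A)=c(A)\quad\text{for some function }c. \tag{5}$$

*Then there is a map $\psi$ such that $(H_3,\psi(A))$ has the distribution of $(H_3,\tilde A)$. If, moreover, $c(A)$ is a function of $\psi(A)$ for every image $c$ of $M$, then $\psi$ is one-to-one on a set of probability one.*

*Proof.* By the Borel isomorphism theorem, we may assume that both type spaces are Borel subsets of $[0,1]$.

*Step 1: an isometry.* Let $b,b'$ be bridges of $\tilde M$ with images $f,f'$. They solve (3), so (5) gives functions $c,c'$. Applying Lemma 1 in both models, for bounded $w$,

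$$E[w(H_2)c(A)c'(A)]=E[w(H_2)b(Z_2)b'(Z_3)]=\tilde E[w(H_2)f(\tilde A)f'(\tilde A)]. \tag{6}$$

Taking $w=1$ shows that $f\mapsto c$ is a well-defined linear isometry. By Assumption N2 for $\tilde M$, it extends to an isometry $V:L^2(\tilde\pi)\to L^2(\pi)$, and $V1=1$. Lemma 1 at $t=3$ also gives

$$E[w(H_3)\,Vf(A)]=\tilde E[w(H_3)f(\tilde A)] \tag{7}$$

for images $f$. By continuity, (7) holds for all $f\in L^2(\tilde\pi)$.

*Step 2: $V$ preserves products.* Let $f,f'$ be images of $\tilde M$, so that $f,f',Vf,Vf'$ are bounded. By (6) and (7), the function $u=Vf\cdot Vf'-V(ff')$ satisfies $E[u(A)\mid H_2]=0$. By (4),

$$V(ff')=Vf\cdot Vf'. \tag{8}$$

For a fixed image $f'$, both sides are $L^2$-continuous in $f$, so (8) holds for all $f\in L^2(\tilde\pi)$. Now fix a bounded $f$, and let images converge in $L^2$ to an arbitrary $f'$. Both sides of (8) converge in $L^1$. Hence (8) holds for all bounded $f$ and all $f'\in L^2(\tilde\pi)$.

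*Step 3: a change of variable.* Let $\psi=V(\mathrm{id})$, where $\mathrm{id}(a)=a$. By (8), $V(\mathrm{id}^k)=\psi^k$ for all $k\ge0$, so (7) gives $E[w(H_3)\psi(A)^k]=\tilde E[w(H_3)\tilde A^k]$. In particular, $E[\psi(A)^{2k}]\le1$ for all $k$, so $|\psi(A)|\le1$. The Weierstrass theorem gives the first claim.

For the second claim, the functions of $\psi$ form a closed subspace of $L^2(\pi)$. If this subspace contains all images, it is the whole space. Then $A$ is almost surely a function of $\psi(A)$. ∎

*Proof of Theorem 1.* Let $\tilde M$ be observationally equivalent to $M$ and satisfy Assumptions N1 and N2. Equation (3) reads $E[Kb(X_3,A)-Kb(X_2,A)\mid H_2]=0$, so Assumption N3(A) implies (5). Let $\psi$ be given by Lemma 2.

Fix a bounded $\phi(x,y)$, and put $u(x,a)=K\phi(x,a)-\tilde K\phi(x,\psi(a))$. For $t=2,3$ and bounded $w$,

$$E[w(H_t)K\phi(X_t,A)]=E[w(H_t)\phi(Z_t)]=\tilde E[w(H_t)\tilde K\phi(X_t,\tilde A)]=E[w(H_t)\tilde K\phi(X_t,\psi(A))].$$

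Thus $E[u(X_t,A)\mid H_t]=0$ for $t=2,3$. Assumption N3(A) gives $u(X_3,A)=u(X_2,A)=u_0(A)$ for some $u_0$. Since $E[u_0(A)\mid H_2]=0$, (4) gives $u_0=0$. Therefore

$$K\phi(X_t,A)=\tilde K\phi(X_t,\psi(A)),\qquad t=2,3. \tag{9}$$

Equation (9) at $t=3$ and Lemma 2 show that $(Z^3,\psi(A))$ has the distribution of $(Z^3,\tilde A)$.

Finally, let $\phi$ be a bridge of $M$ with image $c$. By (9) at $t=2$ and Assumption N3(B), $c(a)=\tilde K\phi(x,\psi(a))$ almost everywhere for the product of the marginals of $X_2$ and $A$. Integrating over $x$ shows that $c$ is a function of $\psi$. By Lemma 2, $\psi$ is one-to-one. ∎

### A.3 Proof of Theorem 2

**Lemma 3.** *Under Assumptions N1 and F1–F3, every bounded solution of (3) satisfies (5).*

*Proof.* Let $b$ be a solution, and define

$$u(x,a)=Kb(x,a)-\int Kb(x',a)\,\nu(dx'),\qquad v(a)=\int u(x,a)^2\,\nu(dx).$$

By Assumption F2, $v$ is continuous on $S$. If $v=0$ on $S$, then (5) follows from Assumption F1. Suppose not, and let $a^*=\sup\{a\in S:v(a)>0\}$.

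For $a\in S$ near $a^*$, expand $u(x,a)=\sum_i u_i(x)(a^*-a)^i$, where $\int u_i\,d\nu=0$. Some $u_i$ is not $\nu$-almost everywhere zero, since otherwise $v$ would vanish near $a^*$. Fix the first such $i$, and let $\bar u=\operatorname{ess\,sup}_\nu u_i>0$. Uniformly over $\nu$-almost all $x$,

$$u(x,a)=(a^*-a)^i\{u_i(x)+O(|a^*-a|)\}. \tag{10}$$

The set $\Gamma=\{x:u_i(x)>(1-\eta/2)\bar u\}$ has $\nu(\Gamma)>0$. Define

$$\Delta=E[u(X_3,A)\mid H_2,A]-u(X_2,A).$$

Then $|\Delta|\le C$ for some $C$. Also $\Delta=0$ when $A>a^*$, and $E[\Delta\mid H_2]=0$ by (3).

By Assumption F1, the distribution of $X_3$ given $(H_2,A)$ is $\eta\nu+(1-\eta)\nu'$ for a probability measure $\nu'\ll\nu$. Hence $E[u_i(X_3)\mid H_2,A]\le(1-\eta)\bar u$. By (10), there is $\delta>0$ such that

$$\Delta\le-\tfrac14\eta\bar u\,(a^*-A)^i\quad\text{when }X_2\in\Gamma\text{ and }a^*-2\delta<A\le a^*. \tag{11}$$

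Let $\kappa=E[(a^*-A)^i1\{a^*-\delta<A\le a^*\}]$, with $0^0=1$. The set $\{a\in S:v(a)>0,\ a>a^*-\delta\}$ is nonempty and open in $S$, so it has positive probability. It lies in $(a^*-\delta,a^*]$. If $i\ge1$, it excludes $a^*$, because then $v(a^*)=0$. Thus $\kappa>0$.

Now let $w_\ell=1\{Z_1\in B_\ell,\ X_2\in\Gamma\}$. By Assumption F1, $E[w_\ell\mid A]$ lies between $\eta^2\nu(\Gamma)q_\ell(A)$ and $\eta^{-2}\nu(\Gamma)q_\ell(A)$. Using (11),

$$0=\frac{E[w_\ell\Delta]}{\nu(\Gamma)}\le C\eta^{-2}\sup_{a\in S,\ a\le a^*-2\delta}q_\ell(a)\;-\;\tfrac14\eta^3\bar u\kappa\inf_{a\in S,\ a\ge a^*-\delta}q_\ell(a),$$

where an empty supremum is zero. The infimum is positive, since $q_\ell$ is positive and continuous on $S$. By Assumption F3, the right-hand side is negative for large $\ell$, a contradiction. ∎

*Proof of Theorem 2.* Let $\tilde M$ be a competing model as before. Lemmas 2 and 3 give a map $\psi$. Write $\bar A=\psi(A)$.

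Let $b$ be a bridge of $M$ with image $c$, and put $f=\tilde Kb$. For $t=1,2$, the variable $Z_t$ is part of $H_3$, so Lemma 2 gives

$$f(X_t,\bar A)=E[b(Z_t)\mid H_t,\bar A]=E[c(A)\mid H_t,\bar A]. \tag{12}$$

Hence $f(X_1,\bar A)=E[f(X_2,\bar A)\mid X_1,\bar A]$. The distributions of $X_1$ given $\bar A$ and of $X_2$ given $(X_1,\bar A)$ have $\nu$-densities in $[\eta,1/\eta]$. For almost every $\bar a$, the $\nu$-essential oscillation of $f(\cdot,\bar a)$ is therefore at most $1-\eta$ times itself, and so is zero. Thus (12) equals $\bar c=E[c(A)\mid\bar A]$ for $t=1,2$.

Since $Z_1$ is part of $H_2$,

$$E[c(A)^2]=E[b(Z_1)c(A)]=E[b(Z_1)\bar c]=E[c(A)\bar c]=E[\bar c^2].$$

So $c(A)=\bar c$, and $\psi$ is one-to-one by Lemma 2.

It follows that $K(\cdot\mid X_1,A)=\tilde K(\cdot\mid X_1,\psi(A))$, since both are the distribution of $Y_1$ given $(X_1,A)$. By Assumption F1, $(X_1,A)$ and $(X_3,A)$ have equivalent distributions, so the same equality holds at $X_3$. Hence $(Z^3,\psi(A))$ has the distribution of $(Z^3,\tilde A)$. ∎

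### A.4 Proof of Corollary 1

Assumption N2 was checked in Section 2. In case (a), $\varphi_x$ is bounded away from zero near the origin, uniformly in $x$. In case (d), distinct normal distributions are linearly independent (Teicher, 1963).

In cases (a)–(c), $Kb(x,a)$ integrates a bounded function against a normal, Poisson or exponential distribution. It extends holomorphically in $a$ to a complex neighborhood of $S$, with a bound uniform in $x$. Cauchy's estimates give Assumption F2, which is automatic in case (d).

For Assumption F3, take $B_\ell=\{\tau_x^{-1}(y)>\ell\}$ in (a), $B_\ell=\{y=\ell\}$ in (b), and $B_\ell=\{\Lambda_x(y)>\ell\}$ in (c). The ratio $K1_{B_\ell}(x,a)/K1_{B_\ell}(x,a')$ tends to zero uniformly in $x$ and in $a'-a\ge\delta$:

- In (a), this holds because $\{1-\Phi(z+h)\}/\{1-\Phi(z)\}\to0$ as $z\to\infty$ for each $h>0$, where $\Phi$ is the standard normal distribution function.
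- In (b), the ratio is $(a/a')^\ell e^{\lambda(x)(a'-a)}$.
- In (c), the ratio is $e^{-\ell(1/a-1/a')}$.

In (d), fix $x_0$ with $\nu(\{x_0\})>0$. Label the types in increasing order of their variance at $x_0$, breaking ties by the mean, and take $B_\ell=\{x=x_0,\ y>\ell\}$. ∎

### A.5 Proof of Proposition 1

Let $X_t\in\{0,1\}$ and $Y_t,A\in\{-1,1\}$. For a small $\gamma>0$, set $E[Y\mid x,a]=\gamma a$ in $M$ and $\tilde E[Y\mid x,a]=\gamma a/(1+x)$ in $\tilde M$. Both kernels are invertible, so Assumption N2 holds.

We construct a function $u$ of the history, which will be $E[A\mid H_t]$, while $\tilde u=(1+X_t)u$ will be $\tilde E[\tilde A\mid H_t]$. The observed distribution is as follows:

- $X_1$ is uniform, and $u(H_1)=1/4$.
- Given $H_t$, the outcome equals $y$ with probability $(1+y\gamma u)/2$.
- Given $Z^t$, the covariate switches with probability $\rho>0$, where $(1-\rho)^T>1/2$.

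After $X_t=x$ and $Y_t=y$, put

$$u^+=\frac{u+y\gamma}{1+y\gamma u},\qquad \tilde u^+=\frac{\tilde u+y\gamma/(1+x)}{1+y\gamma u},\qquad p=\Pr(X_{t+1}=1\mid Z^t).$$

Define the next value of $u$ to be $u_1=(\tilde u^+-u^+)/p$ if $X_{t+1}=1$, and $u_0=(2u^+-\tilde u^+)/(1-p)$ otherwise. Then

$$(1-p)u_0+pu_1=u^+,\qquad (1-p)u_0+2pu_1=\tilde u^+ .$$

Also, $u^+$ and $\tilde u^+$ have conditional means $u$ and $\tilde u$ given $H_t$. Both sequences are therefore martingales.

At $\gamma=0$, the recursion sets $u$ to zero after a switch and divides it by $1-\rho$ otherwise. So $|u|<1/2$ at all of the finitely many histories, and by continuity this persists for small $\gamma>0$. Then $|u|,|\tilde u|,|u^+|,|\tilde u^+|<1$.

We may therefore adjoin types with $E[A\mid Z^T]=u^+$ and $\tilde E[\tilde A\mid Z^T]=\tilde u^+$. Both joint distributions have full support, which gives Assumption F1. By the martingale property,

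$$\Pr(Y_t=y,A=a\mid H_t)=\tfrac14(1+y\gamma u)(1+au^+)=\tfrac14(1+au)(1+ay\gamma),$$

so Assumption N1 holds in $M$. The same calculation applies to $\tilde M$, with $\tilde u$ and $\gamma/(1+x)$ in place of $u$ and $\gamma$. In $\tilde M$, the average effect is $-\tfrac{\gamma}{2}\tilde E[\tilde A]=-3\gamma/16$. ∎

### A.6 Proof of Theorem 3

Fix $x_0\in\mathcal X$. The bridges form the kernel of the $(m-1)R\times mn$ matrix

$$L_K:\ b\mapsto\big(Kb(x,r)-Kb(x_0,r)\big)_{x\ne x_0,\ r\le R},$$

whose entries are linear in $K$. Say that points $c(1),\dots,c(R)\in\mathbb R^{d-1}$ *interpolate* if there are polynomials $p_r$ of degree at most $j$ with $p_r(c(r'))=1\{r=r'\}$.

**Lemma 4.** *The following holds for almost every $K$. If $R>R^*$, all bridges are constant. If $R\le R^*$, the bridges form a space of dimension $mn-(m-1)R$, and there are bridges $b_1,\dots,b_{d-1}$ whose images $c=(c_1,\dots,c_{d-1})$ interpolate.*

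*Proof.* We first construct one example $K^\circ$, allowing negative entries. Let $V_x\subset\mathbb R^R$ be the column space of the $R\times n$ matrix $(K(y\mid x,r))_{r,y}$. Every subspace of dimension at most $n$ that contains the vector $\mathbf 1$ arises from some real matrix whose rows sum to one. The images form the space $\bigcap_xV_x$, and

$$\dim\ker L_K=\dim\bigcap_xV_x+\sum_x(n-\dim V_x).$$

Let $\mathbf 1,e_1,\dots,e_{R-1}$ be a basis of $\mathbb R^R$. When $R\le R^*$, choose it so that the $R$ points $(e_1(r),\dots,e_{d-1}(r))$ interpolate. This is possible for the following reason. The polynomials of degree at most $j$ form a space of dimension at least $R$, and point evaluations span its dual. We can therefore extend $d$ affinely independent points to $R$ points with linearly independent evaluations.

If $R\le n$, take $V_x=\mathbb R^R$. If $R>n$, take $V_x=\operatorname{span}(\mathbf 1,e_i:i\notin J_x)$ for sets $J_x$ of size $R-n$, chosen as follows.

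- If $R>R^*$, then $m(R-n)\ge R-1$, so the $J_x$ can cover $\{1,\dots,R-1\}$.
- If $R\le R^*$, then $m(R-n)=R-d$, so the $J_x$ can partition $\{d,\dots,R-1\}$.

When $R>R^*$, this gives $\dim\ker L_{K^\circ}=1$. When $R\le R^*$, it gives $\dim\ker L_{K^\circ}=mn-(m-1)R$, and $e_1,\dots,e_{d-1}$ are images.

In both cases $L_{K^\circ}$ has the largest possible rank. A minor of that size is therefore a nonzero polynomial in $K$, which proves the dimension claims. Where this minor is nonzero, Cramer's rule gives bridges $b_i(K)$ that are rational in $K$ and have images $e_i$ at $K^\circ$. Their images interpolate whenever a certain $R\times R$ determinant is nonzero. That determinant is rational in $K$ and nonzero at $K^\circ$, so it is nonzero almost everywhere. ∎

*Proof of part (i).* Define two matrices, with rows indexed by $z\in\mathcal X\times\mathcal Y$ and with $x\ne x_0$:

$$W_{z,r}=\Pr(Z_1=z,X_2=x_0,A=r),\qquad W'_{z,(x,r)}=\Pr(Z_1=z,X_2=x_0,X_3=x,A=r).$$

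Their entries are polynomials in $\theta$. With the other parameters fixed at interior values, $W$ fills an open set of matrices as $g_2$ varies, and so does $W'$ as $g_3$ varies. Since $R\le(m-1)R<mn$, both have full column rank for almost every $\theta$. Fix an interior $\theta$ with this property and with $K$ as in Lemma 4, and let $\tilde\theta$ be observationally equivalent.

Every bridge $b$ of $\tilde K$ solves (3). Under $\theta$, equation (3) implies $W'L_Kb=0$, and hence $L_Kb=0$. So $\ker L_{\tilde K}\subset\ker L_K$. The first space has dimension at least $mn-(m-1)R$, which is the dimension of the second. The two spaces are therefore equal.

In particular, $b_1,\dots,b_{d-1}$ are bridges of $\tilde K$, with images $\tilde c$, say. By Lemma 1, for every polynomial $p$ of degree at most $T-t+1$,

$$E[w(H_t)\,p(c(A))]=\tilde E[w(H_t)\,p(\tilde c(\tilde A))]. \tag{13}$$

Write $p(c)$ for the vector $(p(c(r)))_{r\le R}$. Since $T\ge j+2$, (13) at $t=2$ gives $Wp(c)=\tilde Wp(\tilde c)$ whenever $\deg p\le j+1$.

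Taking $p=p_r$ shows that $\tilde Wp_r(\tilde c)$ is the $r$th column of $W$. So $\tilde W$ has full column rank, and $p_r(\tilde c)\ne0$. Next take $p(s)=(s_i-c_i(r))p_r(s)$. Then $p(c)=0$, and hence $p(\tilde c)=0$. It follows that $\tilde c(\tilde r)=c(r)$ at any $\tilde r$ with $p_r(\tilde c(\tilde r))\ne0$. The $R$ points $c(r)$ are distinct, so after permuting the types of $\tilde\theta$ we have $\tilde c=c$.

Now apply (13) with $p=p_r$ and $t=T-j+1\ge3$. It shows that $(H_t,A)$ has the same distribution in both models. This distribution has full support, so it determines $\pi$, $K$ and $g_1,\dots,g_t$. ∎

*Proof of part (ii).* Let $\theta$ be interior, with only constant bridges. The distribution of $Z^T$ is a polynomial function of $\theta$. We claim that its derivative with respect to $g=(g_1,\dots,g_T)$ maps onto the space of vectors whose entries sum to zero.

If not, there is a nonconstant function $\phi(z^T)$ such that $E[\phi(Z^T)]$ has zero derivative in $g$. Fix $z^{T-1}$, and put $b=\phi(z^{T-1},\cdot)$. Moving mass from $x'$ to $x$ in $g_T(\cdot\mid z^{T-1},r)$ changes $E[\phi(Z^T)]$ at the rate

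$$\Pr(Z^{T-1}=z^{T-1},A=r)\,\{Kb(x,r)-Kb(x',r)\}.$$

The probability is positive, so $b$ is a bridge and is therefore constant. Thus $\phi$ depends only on $z^{T-1}$. Repeating the argument with $g_{T-1},\dots,g_1$ shows that $\phi$ is constant, a contradiction.

By the implicit function theorem, for every $(\tilde\pi,\tilde K)$ near $(\pi,K)$ there is an interior $\tilde g$ that leaves the distribution of $Z^T$ unchanged. ∎
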